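\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,mathtools,geometry,hyperref}
\numberwithin{equation}{section}
\newtheorem{mainthm}{Theorem}
\newtheorem{con}{Conjecture}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\bS}{\mathbb S}
\newcommand{\cH}{\mathcal H}
\newcommand{\cD}{\mathcal D}
\newcommand{\sN}{\mathsf N}
\newcommand{\sm}{\mathsf m}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\RCD}{\operatorname{RCD}}
\newcommand{\AVR}{\operatorname{AVR}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\ud}{\mathrm d}
\newcommand{\step}[2]{\medskip\noindent$\mathrm{(#1)}$ \textit{#2.}}

\begin{document}
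\title[Sharp spectral comparison in large degrees]{Sharp spectral comparison with the sphere and Yau's dimension conjecture in large degrees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Colding and Minicozzi asked whether the Laplace eigenvalues of a closed $n$-manifold with $\Ric\geq n-1$ dominate those of the unit sphere. Aryan and Lin--Wang--Xu showed that they need not when $n\geq3$. We prove that the counting inequality which motivated the question holds in every dimension, with at most finitely many exceptional degrees. For every integer $k\geq k_n$, the number of eigenvalues not exceeding $k(k+n-1)$ is at most the corresponding number for the sphere, with equality only for the sphere. The threshold $k_n$ depends on the dimension alone, and the result holds on all noncollapsed $\RCD(n-1,n)$ spaces. When the volume is almost maximal, the inequality holds for every integer $k$. We deduce that Yau's conjectured Euclidean bound for harmonic functions of polynomial growth holds above a dimensional threshold on every manifold with $\Ric\geq0$, unless it has Euclidean volume growth and more than one tangent cone at infinity. Recent counterexamples show that this exception is necessary. In particular, the bound holds in large degrees on all manifolds of nonnegative sectional curvature.
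\end{abstract}
\maketitle

\section{Introduction}
\subsection{Background}
Throughout, $n\geq2$. For a complete manifold $M^{n+1}$, let $h_k(M)$ be the dimension of the space of harmonic functions satisfying $|u|\leq C(1+d(p,\cdot))^k$. For integers $k\geq0$ we have $h_k(\R^{n+1})=\sN(k)$, where $\sN$ is the polynomial
\begin{equation}\label{eq:N}
\sN(k):=\binom{k+n}{n}+\binom{k+n-1}{n}=\frac{(2k+n)(k+1)\cdots(k+n-1)}{n!}.
\end{equation}
Colding and Minicozzi \cite{CM97,CM98} proved that $h_k(M)\leq C_nk^n$ for $k\geq1$ when $\Ric\geq0$. Yau had also proposed a sharp bound.

\begin{con}[cf.\ Problem 48 in \cite{Yau}]\label{con:yau}
If $M^{n+1}$ is complete and $\Ric\geq0$, then $h_k(M)\leq\sN(k)$ for every integer $k\geq1$.
\end{con}

The basic test case is the cone over a closed manifold $X^n$ with $\Ric\geq n-1$. Let $0=\lambda_1<\lambda_2\leq\cdots$ be the eigenvalues of $X$. Define the \emph{degrees} $\alpha_j\geq0$ and the counting function $N_X$ by
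\[
\lambda_j=\alpha_j(\alpha_j+n-1),\qquad N_X(k):=\#\{j:\alpha_j\leq k\}.
\]
The $\alpha_j$ are the homogeneities of harmonic functions on the cone. On the unit sphere they are integers, and $N_{\bS^n}(k)=\sN(k)$ at every integer $k\geq0$. This led Colding and Minicozzi to the following problem. It would also follow from Milman's conjectured spherical version of Caffarelli's contraction theorem, when $X$ is diffeomorphic to $\bS^n$.

\begin{con}[cf.\ {\cite[p.~261]{CM98}} and Conjecture 3 in \cite{Mil}]\label{con:CM}
If $X^n$ is closed and $\Ric\geq n-1$, then $\lambda_j(X)\geq\lambda_j(\bS^n)$ for every $j$.
\end{con}

Conjecture~\ref{con:CM} is false. Aryan \cite{Ary} found counterexamples on spheres of dimension $n\geq4$, and Lin, Wang and Xu \cite{LWX} found one for $n=3$. These metrics can be taken arbitrarily close to the round one. They push the first eigenvalue of a cluster slightly below its spherical value, and so they leave untouched the weaker statement that the cone actually requires.

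\begin{con}[cf.\ Question 1.4 in \cite{LWX}]\label{con:cone}
If $X^n$ is closed and $\Ric\geq n-1$, then $N_X(k)\leq\sN(k)$ for every integer $k\geq1$, with equality only for the unit sphere.
\end{con}

Lin, Wang and Xu proved this for two-spheres and left higher dimensions open. Conjecture~\ref{con:yau} has meanwhile been disproved \cite{OA1,OA2}. On $\R^3$ it fails for all sufficiently large $k$, by a fixed factor, with a metric depending on $k$ \cite{OA2}. These examples do not decide Conjecture~\ref{con:cone}, nor Conjecture~\ref{con:yau} for manifolds asymptotic to a single cone.

\subsection{Main Results}
Let $\mathcal X_n$ be the class of noncollapsed $\RCD(n-1,n)$ spaces. It contains the closed connected $n$-manifolds with $\Ric\geq n-1$, and the cross-sections of tangent cones at infinity of $(n+1)$-manifolds with $\Ric\geq0$ and Euclidean volume growth. For $X\in\mathcal X_n$ put
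\[
v(X):=\frac{\cH^n(X)}{\cH^n(\bS^n)},\qquad \eps(X):=\min\{1,\lambda_{n+2}(X)-n\}.
\]
Then $v\leq1$ and $\eps\geq0$, and equality in either characterizes the unit sphere.

\begin{mainthm}\label{thm:spec}
There are positive constants $k_n,c_n,\theta_n$, depending only on $n$, such that every $X\in\mathcal X_n$ satisfies
\begin{equation}\label{eq:main}
N_X(k)\leq\bigl(1-c_n\eps(X)\bigr)\sN(k)\qquad\text{for all real }k\geq k_n.
\end{equation}
In particular $N_X(k)\leq\sN(k)$ for $k\geq k_n$, and equality for one such $k$ forces $X=\bS^n$. If $v(X)\geq1-\theta_n$, then $N_X(k)\leq\sN(k)$ for every integer $k\geq0$.
\end{mainthm}

Thus in each dimension Conjecture~\ref{con:cone} holds in all but finitely many degrees. The theorem also limits the failure of Conjecture~\ref{con:CM} at large indices. An eigenvalue never falls as far as the preceding spherical cluster, and the conjecture is true at the last index of each cluster (Corollary~\ref{cor:CM}). At the first index it is false for every large cluster when $n\geq4$, by the construction in \cite[Section~3]{Ary}.

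For a complete manifold $M^{n+1}$ with $\Ric\geq0$, write $\AVR(M)\in[0,1]$ for the limit of $\vol B(p,R)$ divided by the volume of the Euclidean ball of radius $R$.

\begin{mainthm}\label{thm:yau}
There is $k_n'$, depending only on $n$, with the following property. Let $M^{n+1}$ be complete and connected with $\Ric\geq0$. Suppose that $\AVR(M)=0$, or that the tangent cone of $M$ at infinity is unique. Then
\[
h_k(M)\leq\sN(k)\qquad\text{for all real }k\geq k_n',
\]
and equality for one such $k$ forces $M=\R^{n+1}$. If the tangent cone is unique and $\AVR(M)\geq1-\theta_n$, then the inequality holds for every integer $k\geq0$.
\end{mainthm}

The hypothesis holds for every manifold of nonnegative sectional curvature \cite{BBI}. It also holds for every Ricci-flat manifold of Euclidean volume growth that has one tangent cone with smooth cross-section \cite{CM14}. By \cite{OA2} it cannot be dropped.

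\subsection{Related Work}
For a fixed nonround $X$, Weyl's law gives $N_X(k)<\sN(k)$ beyond a threshold depending on $X$. Huang \cite{XH} proved the corresponding asymptotic formula for $h_k$ on manifolds with a unique tangent cone, following work of Li and Wang \cite{LW} on nonnegative sectional curvature. Such arguments say nothing uniform. As $v(X)\to1$, the gain $(1-v)k^n$ in the Weyl term is smaller than the size $k^{n-1}$ of one cluster throughout the growing range $k\ll(1-v)^{-1}$. The counterexamples of \cite{Ary} lie in this range. The heat trace inequality of B\'erard and Gallot \cite{BG} is uniform, but it gives the counting inequality only up to a constant factor; see also \cite{Mil}.

Exact results were known in degree one \cite{LT} and for $n=2$. In the latter case, \cite{LWX} proves Conjecture~\ref{con:CM} on two-spheres, and Conjecture~\ref{con:yau} for three-manifolds with nonnegative sectional curvature and Euclidean volume growth. Aryan, Han and Zhu \cite{AHZ} constructed contracting transport maps onto such two-spheres and onto convex hypersurfaces of spheres. Cai and Lai \cite{CL} study Yau's problem on locally conformally flat manifolds. Donnelly \cite{Don} showed that $h_k(M)$ can exceed its Euclidean value for a noninteger $k<2$.

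Our proof borrows several ideas. Commutator sum rules for eigenvalues are due to Harrell and Stubbe \cite{HS}. The first $n+1$ nonconstant eigenfunctions serve as coordinates in the pinching theorems of Petersen \cite{Pet} and Aubry \cite{Aub}. Our majorant of the counting function plays the role of the Beurling--Selberg function \cite{Vaa}, and step (v) of Proposition~\ref{prop:trace} is an elementary double operator integral estimate \cite{BS}. The case $\AVR=0$ of Theorem~\ref{thm:yau} is a variant of the counting argument of \cite{CM98,Li}.

\subsection{Proof Sketch}
\underline{\textit{Proof Sketch of Theorem~\ref{thm:spec}}}: Compactness handles spaces whose volume is bounded away from the maximum. We may therefore assume that $\eps=\eps(X)$ is small, but we can assume no relation between $\eps$ and $k$. We look for a gain of order $\eps k^n$, so all errors must be $o(\eps k^n)$.

Let $\sm(\alpha):=\sN(\alpha)-\sN(\alpha-1)$, which interpolates the spherical multiplicities, and define
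\begin{equation}\label{eq:D}
\cD S(\alpha):=\frac{\sN(\alpha)S(\alpha)-\sN(\alpha-1)S(\alpha-1)}{\sm(\alpha)},\qquad \tr\cD S:=\sum_j\cD S(\alpha_j).
\end{equation}
On the sphere the sum telescopes and $\tr\cD S=0$. This also follows from a sum rule, because multiplication by a coordinate function changes the degree by exactly one. On $X$ we multiply by the first eigenfunctions instead. Their Hessians differ from the spherical ones by $O(\sqrt\eps)$ in $L^2$, but only by $O(\eps)$ in $L^1$. Using the second bound, we prove that $\tr\cD S=o(\eps k^n)$ for functions $S$ that vary on the scale $k$, apart from one corner smoothed on the scale $1$.

Such a function $S$ compares a majorant of $N_X(k)$ with the Poisson trace $\sum_je^{-\alpha_j/k}$. The Li--Yau inequality on the cone shows that the ratio of the Poisson traces of $X$ and $\bS^n$ is monotone. The gain $c\eps$ coming from the first cluster therefore persists at the scale $k$, and this gives \eqref{eq:main}.

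\underline{\textit{Proof Sketch of Theorem~\ref{thm:yau}}}: If $\AVR>0$, we apply Theorem~\ref{thm:spec} to the cross-section of the tangent cone. If $\AVR=0$, large balls are collapsed, and a covering argument gives $h_k=o(k^n)$ uniformly in $M$.

\subsection{Additional Remarks}
\begin{itemize}
\item The constant $k_n$ comes from a compactness argument and is not explicit. We do not know whether $N_X(k)\leq\sN(k)$ for the remaining integers $k<k_n$ when $v(X)<1-\theta_n$.
\item Theorem~\ref{thm:spec} does not answer the question in \cite{Ary} of whether Conjecture~\ref{con:CM} holds under $\operatorname{Sec}\geq1$.
\end{itemize}

\subsection{Organization}
Section~2 lists the results we quote. Theorem~\ref{thm:spec} is proved in Section~3 and Theorem~\ref{thm:yau} in Section~4.

\section{Preliminaries}
Constants $C,c>0$ depend only on $n$. For $X\in\mathcal X_n$, integrals are taken with respect to the probability measure $\mu$ proportional to $\cH^n$, and $\phi_j$ is a real orthonormal basis of eigenfunctions. We write $P_t$ for the heat semigroup and $p_t$ for its kernel. We use the following facts.

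\begin{enumerate}
\item[(F1)] We have $\operatorname{diam}X\leq\pi$, the Bishop--Gromov inequality, $v(X)\leq1$ and $\lambda_2\geq n$. If $v(X)=1$ or $\lambda_{n+2}=n$, then $X=\bS^n$ \cite{EKS,Ket2,HM}. In particular, $\alpha_1=0$ and $\alpha_j\geq1$ for $j\geq2$.
\item[(F2)] A sequence in $\mathcal X_n$ with $\inf v>0$ has a subsequence converging to a member of $\mathcal X_n$, with convergence of the volume and of each eigenvalue \cite{DPG,GMS}. If pointed noncollapsed $\RCD(0,N)$ spaces have unit balls of volume tending to zero, then any Gromov--Hausdorff limit has Hausdorff dimension at most $N-1$ \cite{DPG}.
\item[(F3)] Weyl's law holds: $N_X(k)/\sN(k)\to v(X)$ as $k\to\infty$ \cite{AHT,ZZ}.
\item[(F4)] We have $|\nabla P_tf|^2\leq P_t|\nabla f|^2$ and \cite{JLZ}
\[
p_t(z,y)+\sqrt t\,|\nabla p_t(z,\cdot)|(y)\leq\frac{C}{\mu(B(z,\sqrt t))}e^{-d(y,z)^2/5t}.
\]
\item[(F5)] The tangent module has dimension $n$. Finite linear combinations $f$ of eigenfunctions are Lipschitz and have Hessians in $L^2$, which obey the usual product rules and satisfy $\tr\nabla^2f=\Delta f$. The function $|\nabla f|^2$ lies in $W^{1,2}$, and as measures
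\[
\tfrac12\Delta|\nabla f|^2\geq\bigl(|\nabla^2f|^2+\la\nabla f,\nabla\Delta f\ra+(n-1)|\nabla f|^2\bigr)\mu.
\]
See \cite{Gig,Han,DPG}.
\item[(F6)] The cone over $X$ is $\RCD(0,n+1)$ \cite{Ket1}. Its heat kernel $\bar p_t$ satisfies the Li--Yau inequality \cite{Jia}, so $t^{(n+1)/2}\bar p_t$ is nondecreasing in $t$. With $\nu=(n-1)/2$ and $z=1/2t$, separation of variables gives \cite{Che,Din,ZH}
\[
\int_X\bar p_t\bigl((1,y),(1,y)\bigr)\,\ud\mu(y)=ze^{-z}\sum_jI_{\alpha_j+\nu}(z),
\]
where $I$ denotes the modified Bessel function.
\end{enumerate}

For $K\geq2$ put $e_K(f):=f^2+K^{-2}|\nabla f|^2$. Then
\begin{equation}\label{eq:sup}
\sum_{\alpha_j\leq10K}e_K(\phi_j)\leq CK^n\qquad\text{a.e.}
\end{equation}
Indeed, any $f$ in the span of these eigenfunctions equals $P_{K^{-2}}\tilde f$ with $\int e_K(\tilde f)\leq C\|f\|_2^2$. By (F1) and (F4), $e_K(f)\leq CK^n\|f\|_2^2$. Applying this to the $n+1$ components of $(f,K^{-1}\nabla f)$ at a point gives \eqref{eq:sup}.

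From \eqref{eq:N} we obtain $\sN(-1)=0$, $\sN(0)=\sm(0)=1$, and
\begin{equation}\label{eq:ratios}
\frac{n\sN(\alpha)}{\sm(\alpha)}=\frac{(2\alpha+n)(\alpha+n-1)}{2\alpha+n-1},\qquad
\frac{n\sN(\alpha-1)}{\sm(\alpha)}=\frac{(2\alpha+n-2)\alpha}{2\alpha+n-1}.
\end{equation}
Hence $\cD S(0)=S(0)$, and by (F1) the sum $\tr\cD S$ involves only the values of $S$ on $[0,\infty)$. Finally, for $0<r<1$ set
\[
Z(r):=\sum_{l\geq0}\sm(l)r^l=\frac{1+r}{(1-r)^n},\qquad \Theta_X(r):=\frac1{Z(r)}\sum_jr^{\alpha_j}.
\]

\section{Proof of Theorem~\ref{thm:spec}}
We begin with three lemmas that do not require $X$ to be close to the sphere.

\begin{lem}\label{lem:mono}
The function $\Theta_X$ is nonincreasing, with $\Theta_X(0+)=1$ and $\Theta_X(1-)=v(X)$.
\end{lem}
\begin{proof}
By (F6), the function $Y(z):=z^{-\nu}e^{-z}\sum_jI_{\alpha_j+\nu}(z)$ is nonincreasing. Since $\int_0^\infty e^{-z\cosh s}I_a(z)\,\ud z=e^{-as}/\sinh s$, we have
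\[
\frac{(\cosh s-1)^{\nu+1}}{\sinh s}\sum_je^{-(\alpha_j+\nu)s}=\int_0^\infty e^{-y}y^\nu\,Y\Bigl(\frac y{\cosh s-1}\Bigr)\ud y.
\]
The right side is nondecreasing in $s$, and the left side is $2^{-\nu}\Theta_X(e^{-s})$. The two limits follow from $\alpha_2>0$ and (F3).
\end{proof}

\begin{lem}\label{lem:collapse}
Let $N\in\{n,n+1\}$. For a noncollapsed $\RCD(0,N)$ space with base point $p$, put
\[
I(s):=\int_{B(p,4)}\frac{\ud\cH^N(y)}{\cH^N(B(y,s))}.
\]
Then $I(s)\leq(8/s)^N$ for $s\leq8$. For each $\eta>0$ there is $\theta=\theta(n,\eta)>0$ such that $I(s)\leq\eta s^{-N}$ whenever $\cH^N(B(p,4))\leq\theta$ and $s\leq\theta$.
\end{lem}
\begin{proof}
If $B$ is a ball of radius $\rho\geq s/2$, then Bishop--Gromov gives $\cH^N(B(y,s))\geq(s/2\rho)^N\cH^N(B)$ for $y\in B$. So $B$ contributes at most $(2\rho/s)^N$ to the integral, which proves the first claim.

Suppose that the second claim fails along a sequence of spaces whose volumes and radii $s_i$ tend to zero. By (F2), a limit space is $\cH^N$-null. Its closed ball of radius $5$ is covered by finitely many balls of radii $\rho_a$ with $\sum_a(4\rho_a)^N<\eta$. For large $i$, the ball $B(p_i,4)$ is covered by balls of radii $2\rho_a\geq s_i$. Hence $I(s_i)<\eta s_i^{-N}$, a contradiction.
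\end{proof}

\begin{lem}\label{lem:weyl}
We have $\sup_{X\in\mathcal X_n}|N_X(k)/\sN(k)-v(X)|\to0$ as $k\to\infty$.
\end{lem}
\begin{proof}
It suffices to consider $X_i\in\mathcal X_n$ and $k_i\to\infty$ with $v(X_i)\to v$, and to prove convergence along a subsequence. If $v=0$, then (F4) and Lemma~\ref{lem:collapse} give
\[
N_{X_i}(k_i)\leq C\int p_{k_i^{-2}}(y,y)\,\ud\mu(y)\leq CI(1/k_i)=o(k_i^n).
\]
If $v>0$, we may assume that $X_i\to X$ as in (F2). Since $\Theta_{X_i}\leq1$, the series defining $\Theta_{X_i}(r)$ have uniformly small tails, so $\Theta_{X_i}(r)\to\Theta_X(r)$. For fixed $r<1$ and $s>0$, Lemma~\ref{lem:mono} gives
\[
v(X_i)\leq\Theta_{X_i}(e^{-s/k_i})\leq\Theta_{X_i}(r)
\]
for large $i$. Letting $i\to\infty$ and then $r\to1$, we find that $k_i^{-n}\sum_je^{-s\alpha_j(X_i)/k_i}\to2vs^{-n}$. The continuity theorem for Laplace transforms gives $k_i^{-n}N_{X_i}(k_i)\to2v/n!$, as required.
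\end{proof}

For the next two results, assume that $\lambda_{n+2}\leq n+1$, so that $\eps=\lambda_{n+2}-n$. Put $\gamma:=1/(4n)$. For $1\leq a,b\leq n+1$ define
\[
u_a:=\frac{\phi_{a+1}}{\sqrt{n+1}},\qquad T_a:=\nabla^2u_a+u_ag,\qquad H_{ab}:=u_au_b+\la\nabla u_a,\nabla u_b\ra.
\]
On the sphere $T=0$ and $H=I$. Using Hilbert--Schmidt norms, set
\[
h:=|H-I|,\qquad\Omega:=\{h>1/2\}.
\]
By \eqref{eq:sup}, the functions $u_a$, $|\nabla u_a|$ and $h$ are bounded by $C$. For $\xi\in\R^{n+1}$ write $u_\xi=\sum_a\xi_au_a$ and $T_\xi=\sum_a\xi_aT_a$. At almost every point, $\mathbf M\xi:=(u_\xi,\nabla u_\xi)$ is a linear map between two spaces of dimension $n+1$, and $H=\mathbf M^*\mathbf M$. Hence $|\mathbf M\mathbf M^*-I|=h$. In particular,
\begin{equation}\label{eq:dual}
\Bigl|\sum_au_a^2-1\Bigr|\leq h,\qquad\Bigl|\sum_au_a\nabla u_a\Bigr|\leq h.
\end{equation}

\begin{lem}\label{lem:coord}
We have $\int(|T|^2+h)\leq C\eps$ and $\mu(\Omega)\leq C\eps^{1+2\gamma}$. For every measurable $w$ with $0\leq w\leq1$,
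\begin{equation}\label{eq:UI}
\int(|T|+\eps)w\leq C\eps\Bigl(\Bigl(\int w^2\Bigr)^\gamma+\eps^\gamma\Bigr).
\end{equation}
\end{lem}
\begin{proof}
Let $|\xi|=1$. The function $\Delta u_\xi+nu_\xi$ and its gradient are bounded by $C\eps$. Therefore (F5) gives
\[
\tfrac12\Delta\bigl(u_\xi^2+|\nabla u_\xi|^2\bigr)\geq\bigl(|\nabla^2u_\xi|^2-nu_\xi^2-C\eps\bigr)\mu\geq\bigl(|T_\xi|^2-C\eps\bigr)\mu.
\]
The measure on the left has total mass zero. Thus $\int|T|^2\leq C\eps$ and, by polarization, each measure $\Delta H_{ab}$ has total variation at most $C\eps$. Also $|\int H-I|\leq C\eps$.

Let $p=2n/(2n-1)$. By (F4), the norm $\|p_t(z,\cdot)-1\|_{W^{1,p}}$ is at most $Ct^{-3/4}$ for $t\leq1$. By the spectral gap it is at most $Ce^{-t}$ for $t\geq1$. Since
\[
H-\int H=-\int_0^\infty\!\!\int\bigl(p_t(z,\cdot)-1\bigr)\,\ud(\Delta H)(z)\,\ud t,
\]
we conclude that
\begin{equation}\label{eq:Lp}
\|h\|_p+\|\nabla H\|_p\leq C\eps.
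\end{equation}
As $p\geq1+2\gamma$, this proves the bounds on $\int h$ and $\mu(\Omega)$.

We next show that $|T|\leq C|\nabla H|$ outside $\Omega$. Differentiation gives
\begin{equation}\label{eq:gradH}
(\nabla_yH)(\xi,\xi')=T_\xi(y,\nabla u_{\xi'})+T_{\xi'}(y,\nabla u_\xi).
\end{equation}
Outside $\Omega$ the map $\mathbf M$ has a bounded inverse. For tangent vectors $x,y,z$, put $\xi(x)=\mathbf M^{-1}(0,x)$ and $\tau(x,y,z)=T_{\xi(x)}(y,z)$. The tensor $\tau$ is symmetric in $y,z$, and \eqref{eq:gradH} bounds $\tau(x,y,z)+\tau(z,y,x)$ by $C|\nabla H|$ on unit vectors. As in the formula for the Christoffel symbols, these two properties imply $|\tau|\leq C|\nabla H|$. For the remaining vector $\xi_0=\mathbf M^{-1}(1,0)$, we have $T_{\xi_0}(y,z)=(\nabla_yH)(\xi_0,\xi(z))$. This proves the claim.

Finally, H\"older's inequality and \eqref{eq:Lp} give
\[
\int|T|w\leq C\|\nabla H\|_p\|w\|_{2n}+\|T\|_2\,\mu(\Omega)^{1/2}\leq C\eps\Bigl(\int w^2\Bigr)^{1/2n}+C\eps^{1+\gamma},
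\]
and \eqref{eq:UI} follows.
\end{proof}

For $k\geq2$, call $S\in C^3([-\frac12,\infty))$ \emph{$k$-admissible} if
\[
|S^{(i)}(\alpha)|\leq(\alpha+2)^{-i}\Bigl(1+\frac{|\alpha|}k\Bigr)^{-n-1}+k^{-1}\mathbf 1_{\{|\alpha-k|\leq1\}},\qquad0\leq i\leq3.
\]
The following estimate is the main step of the proof.

\begin{prop}\label{prop:trace}
There is a bounded function $\eta$, depending only on $n$, with $\eta(k)\to0$ as $k\to\infty$, such that every $k$-admissible $S$ satisfies
\[
|\tr\cD S|\leq C\eps k^n\bigl(\eps^\gamma+\eta(k)\bigr).
\]
\end{prop}

\begin{proof}
\step{i}{Reduction to one dyadic scale} Let $K\geq2$ and $\kappa\in[0,2K]$. Suppose that $S\in C^3(\R)$ is supported in $[K/2-2,\,2K-2]$, that $|S|\leq1$, and that
\begin{equation}\label{eq:piece}
|S^{(i)}(\alpha)|\leq K^{-i}+K^{-1}\mathbf 1_{\{|\alpha-\kappa|\leq1\}},\qquad1\leq i\leq3.
\end{equation}
We will prove that
\begin{equation}\label{eq:goal}
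|\tr\cD S|\leq C\eps K^n\bigl(\eps^\gamma+K^{-1/2}+\sigma(K)^\gamma\bigr),
\end{equation}
where
\[
\sigma(K):=\sup_{X\in\mathcal X_n}\ \sup_{0\leq\kappa\leq2K}K^{-n}\#\{j:|\alpha_j-\kappa|\leq\sqrt K\}.
\]
The function $\sigma$ is bounded by \eqref{eq:sup}, and it tends to zero by Lemma~\ref{lem:weyl}.

This suffices. A smooth dyadic partition of unity in $\alpha+2$ writes a $k$-admissible function on $[0,\infty)$ as a sum over $K=2,4,8,\ldots$ of functions of the above type, with coefficients at most $C(1+K/k)^{-n-1}$. The numbers $(K/k)^n(1+K/k)^{-n-1}$ have bounded sum, and their sum over $K\leq\sqrt k$ tends to zero. Summing \eqref{eq:goal} therefore proves the proposition.

From now on let $J:=\{j:\alpha_j\leq10K\}$ and $\delta_{jl}:=\lambda_l-\lambda_j$.

\step{ii}{Sum rules} Fix a smooth compactly supported function on symmetric matrices that equals $H^{-1}$ when $|H-I|\leq1/2$, and let $A$ be its value at $H$. Then $|A-I|\leq Ch$, and $|\nabla A|\leq C|T|$ by \eqref{eq:gradH}. The vector fields $Y_a:=\sum_bA_{ab}\nabla u_b$ are bounded and satisfy
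\begin{equation}\label{eq:Y}
|Y_a-\nabla u_a|\leq Ch,\qquad|\dv Y_a-\Delta u_a|\leq C(|T|+h).
\end{equation}
Outside $\Omega$ we have $\mathbf MH^{-1}\mathbf M^*=I$, and hence
\begin{equation}\label{eq:frame}
\sum_aY_a\otimes\nabla u_a=g\qquad\text{outside }\Omega.
\end{equation}
Consider the operators
\[
U^af=u_af,\qquad Q^af=2\la\nabla u_a,\nabla f\ra+f\Delta u_a,\qquad B^af=2\la Y_a,\nabla f\ra+f\dv Y_a,
\]
and their matrices $U^a_{jl}=\int\phi_jU^a\phi_l$, and so on. Integration by parts gives
\begin{equation}\label{eq:B}
Q^a_{jl}=\delta_{jl}U^a_{jl},\qquad B^a_{jl}=\int\bigl(\phi_j\la Y_a,\nabla\phi_l\ra-\phi_l\la Y_a,\nabla\phi_j\ra\bigr).
\end{equation}
Thus $W_{jl}:=\sum_aB^a_{jl}U^a_{jl}$ is antisymmetric. By Parseval's identity and \eqref{eq:frame},
\begin{equation}\label{eq:mom0}
\sum_lW_{jl}=-\sum_a\int u_a\dv(\phi_j^2Y_a)=\sum_a\int\la Y_a,\nabla u_a\ra\phi_j^2=n+O\Bigl(\int_\Omega\phi_j^2\Bigr).
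\end{equation}
Similarly, $\sum_l\delta_{jl}W_{jl}=\sum_a\int(B^a\phi_j)(Q^a\phi_j)$. Expand this product, using \eqref{eq:frame} for the term quadratic in $\nabla\phi_j$. For the other terms use \eqref{eq:dual}, \eqref{eq:Y} and $\Delta u_a=-nu_a+O(\eps)$. For $j\in J$ this gives
\begin{equation}\label{eq:mom1}
\sum_l\delta_{jl}W_{jl}=4\lambda_j+n^2+O\Bigl(K^2\int_\Omega e_K(\phi_j)+K\int(|T|+h+\eps)e_K(\phi_j)\Bigr).
\end{equation}

We also need to know that $U^a$ nearly changes the degree by one. Write $\lambda=\lambda_{a+1}$. If $f_1,f_2,f_3$ are eigenfunctions with eigenvalues $\ell_1,\ell_2,\ell_3$, then $2\int f_1\la\nabla f_2,\nabla f_3\ra=(\ell_2+\ell_3-\ell_1)\int f_1f_2f_3$. Integrating the identity
\[
2\nabla^2u(\nabla f,\nabla f')=\la\nabla f,\nabla\la\nabla u,\nabla f'\ra\ra+\la\nabla f',\nabla\la\nabla u,\nabla f\ra\ra-\la\nabla u,\nabla\la\nabla f,\nabla f'\ra\ra
\]
therefore yields
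\[
4\int T_a(\nabla\phi_j,\nabla\phi_l)=\bigl(\lambda(\lambda-2)+2(\lambda_j+\lambda_l)-\delta_{jl}^2\bigr)U^a_{jl}.
\]
Set $P(\alpha,\beta):=\bigl((\beta-\alpha)^2-1\bigr)\bigl((\alpha+\beta+n-1)^2-1\bigr)$. Then
\[
P(\alpha_j,\alpha_l)=\delta_{jl}^2-2(\lambda_j+\lambda_l)-n(n-2).
\]
Hence, for a number $\eps_a$ with $|\eps_a|\leq C\eps$,
\begin{equation}\label{eq:E}
P(\alpha_j,\alpha_l)U^a_{jl}=E^a(\phi_j,\phi_l),\qquad E^a(f,f'):=\int\bigl(\eps_au_aff'-4T_a(\nabla f,\nabla f')\bigr).
\end{equation}

\step{iii}{Interpolation} For $\alpha,\beta\geq0$, put $z=(\alpha+\beta-1)/2$ and
\[
G(\alpha):=\frac{S(\alpha)-S(\alpha-1)}{2(2\alpha+n-1)},\qquad F(\alpha):=\frac{S(\alpha)+S(\alpha-1)}2-G(\alpha).
\]
These functions vanish for $\alpha>2K$, and $|F|\leq C$, $|G|\leq CK^{-2}$. From \eqref{eq:ratios} we obtain
\begin{equation}\label{eq:FG}
nF(\alpha)+\bigl(4\alpha(\alpha+n-1)+n^2\bigr)G(\alpha)=n\,\cD S(\alpha).
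\end{equation}
With square brackets denoting divided differences, Newton's formula gives
\begin{gather*}
S(z)=F(\alpha)+G(\alpha)(\beta-\alpha)(\alpha+\beta+n-1)+\bigl((\beta-\alpha)^2-1\bigr)R_0(\alpha,\beta),\\
R_0(\alpha,\beta):=\tfrac14S[\alpha-1,\alpha,z]-G(\alpha).
\end{gather*}
Fix a smooth function $\omega$ on $[0,\infty)$ equal to $((t+n-1)^2-1)^{-1}$ for $t\geq1$, and put $R(\alpha,\beta):=R_0(\alpha,\beta)\,\omega(\alpha+\beta)$. Unless $j=l=1$, we have $\alpha_j+\alpha_l\geq1$, and so
\[
S\Bigl(\frac{\alpha_j+\alpha_l-1}2\Bigr)=F(\alpha_j)+G(\alpha_j)\delta_{jl}+R(\alpha_j,\alpha_l)P(\alpha_j,\alpha_l).
\]
Multiply by $W_{jl}$ and sum over $j,l\in J$, noting that $B^a_{11}=0$. The left side sums to zero by antisymmetry. Extend the sum of the first two terms on the right to all $l$, and apply \eqref{eq:mom0}, \eqref{eq:mom1} and \eqref{eq:FG}. By \eqref{eq:sup} and Lemma~\ref{lem:coord}, the resulting errors are at most $CK^n\mu(\Omega)+C\eps K^{n-1}$. Thus
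\begin{equation}\label{eq:split}
n|\tr\cD S|\leq C\eps K^n(\eps^\gamma+K^{-1})+|\Sigma_1|+|\Sigma_2|,
\end{equation}
where
\[
\Sigma_1:=\sum_{\alpha_j\leq2K}\sum_{l\notin J}\bigl(F(\alpha_j)+G(\alpha_j)\delta_{jl}\bigr)W_{jl},\qquad
\Sigma_2:=\sum_a\sum_{j,l\in J}R(\alpha_j,\alpha_l)B^a_{jl}E^a(\phi_j,\phi_l).
\]

We claim that for $\alpha,\beta\in[0,10K]$ and $d:=1+|\alpha-\kappa|$,
\begin{equation}\label{eq:R}
|R|\leq CK^{-3}d^{-1},\qquad|\partial_\alpha R|\leq CK^{-3}d^{-2}.
\end{equation}
On the support of $R_0$ we have $\alpha+\beta\geq K/2-2$, so $|\omega|\leq CK^{-2}$ and $|\omega'|\leq CK^{-3}$ there. Since $d\leq CK$, it is enough to show that $|R_0|\leq C/(Kd)$ and $|\partial_\alpha R_0|\leq C/(Kd^2)$. For $G$ these bounds follow directly from \eqref{eq:piece}. The $\alpha$-derivative of $S[\alpha-1,\alpha,z]$ is a combination of third divided differences with the same nodes, one of them repeated. There are three cases.
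\begin{itemize}
\item If $d\leq20$, use $|S''|+|S'''|\leq C/K$.
\item If $d>20$ and $|z-\alpha|\leq d/2$, the convex hull of the nodes misses $[\kappa-1,\kappa+1]$. On it, $|S''|\leq K^{-2}$ and $|S'''|\leq K^{-3}$.
\item If $d>20$ and $|z-\alpha|>d/2$, use the recursion for divided differences. First differences are at most $2/K$. Second differences with a node in $\{\alpha-1,\alpha\}$ and a node at $z$ are therefore at most $C/(Kd)$. Those with all nodes in $\{\alpha-1,\alpha\}$ are at most $K^{-2}$. A further division by a difference of nodes of size at least $cd$ gives the bound for the third differences.
\end{itemize}
This proves \eqref{eq:R}.

\step{iv}{High frequencies} For the pairs $(j,l)$ in $\Sigma_1$ we have $\delta_{jl}\geq c\lambda_l\geq cK^2$ and $P(\alpha_j,\alpha_l)\geq\delta_{jl}^2/2$. Hence
\[
|\Sigma_1|\leq CK^{-2}\sum_{a,j,l}|B^a_{jl}||Q^a_{jl}|,\qquad|Q^a_{jl}|\leq\frac{C|E^a(\phi_j,\phi_l)|}{\lambda_l}.
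\]
The vector fields $\lambda_l^{-1/2}\nabla\phi_l$, $l\geq2$, are orthonormal. Bessel's inequality, \eqref{eq:sup} and Lemma~\ref{lem:coord} give, for the sum over these pairs,
\[
\sum_{j,l}|Q^a_{jl}|^2\leq CK^{-2}\sum_{\alpha_j\leq2K}\int\bigl(|T|^2|\nabla\phi_j|^2+\eps^2\phi_j^2\bigr)\leq C\eps K^n.
\]
By \eqref{eq:Y} we also have
\[
\sum_{\alpha_j\leq2K}\|(B^a-Q^a)\phi_j\|_2^2\leq CK^{n+2}\int(h^2+|T|^2)\leq C\eps K^{n+2}.
\]
The Cauchy--Schwarz inequality now gives
\begin{equation}\label{eq:S1}
|\Sigma_1|\leq C\eps K^{n-1}.
\end{equation}

\step{v}{The remainder} Let $I\subset J$, and let $|b_l|\leq1$ for $l\in J$. Put $f_j:=\sum_{l\in J}b_lB^a_{jl}\phi_l$. By \eqref{eq:B}, the matrix $(B^a_{jl})_{j,l\in J}$ has operator norm at most $CK$. Therefore, almost everywhere,
\[
\sum_{j\in J}e_K(f_j)\leq CK^2\sum_{l\in J}e_K(\phi_l)\leq CK^{n+2}.
\]
The function $w:=\bigl(K^{-n}\sum_{j\in I}e_K(\phi_j)\bigr)^{1/2}$ satisfies $w\leq C$ and $\int w^2\leq CK^{-n}\#I$. By \eqref{eq:E}, Cauchy--Schwarz and \eqref{eq:UI},
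\begin{equation}\label{eq:block}
\begin{split}
\Bigl|\sum_{j\in I}\sum_{l\in J}b_lB^a_{jl}E^a(\phi_j,\phi_l)\Bigr|
&=\Bigl|\sum_{j\in I}E^a(\phi_j,f_j)\Bigr|\leq CK^{n+3}\int(|T|+\eps)w\\
&\leq C\eps K^{n+3}\bigl((K^{-n}\#I)^\gamma+\eps^\gamma\bigr).
\end{split}
\end{equation}
To apply this to $\Sigma_2$, write, for $\alpha\in[0,10K]$,
\begin{align*}
R(\alpha,\beta)={}&\mathbf 1_{[0,\kappa]}(\alpha)R(0,\beta)+\int_0^\kappa\mathbf 1_{(t,\kappa]}(\alpha)\,\partial_1R(t,\beta)\,\ud t\\
&+\mathbf 1_{(\kappa,10K]}(\alpha)R(10K,\beta)-\int_\kappa^{10K}\mathbf 1_{(\kappa,t)}(\alpha)\,\partial_1R(t,\beta)\,\ud t.
\end{align*}
Each term is a bounded function of $\beta$ times the indicator in $\alpha$ of an interval with an endpoint at $\kappa$. So \eqref{eq:block} applies, with a weight given by the supremum of the function of $\beta$. By \eqref{eq:R}, the intervals of length at most $\sqrt K$ have total weight at most $CK^{-3}$, and for them $K^{-n}\#I\leq\sigma(K)$. The longer intervals have total weight at most $CK^{-7/2}$, and for them $K^{-n}\#I\leq C$. Thus
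\[
|\Sigma_2|\leq C\eps K^n\bigl(\sigma(K)^\gamma+\eps^\gamma+K^{-1/2}\bigr).
\]
Together with \eqref{eq:split} and \eqref{eq:S1}, this proves \eqref{eq:goal}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:spec}]
By (F1) and (F2), each eigenvalue of $X$ tends to that of $\bS^n$ as $v(X)\to1$. Choose $\theta>0$ so that $v(X)\geq1-\theta$ implies
\begin{equation}\label{eq:near}
\lambda_{n+2}-n\leq\eps_0,\qquad\alpha_{n+2}\leq\tfrac54,\qquad\alpha_{n+3}\geq\tfrac32,
\end{equation}
where $\eps_0\in(0,1)$ will be fixed in step (iii). If $v(X)<1-\theta$, Lemma~\ref{lem:weyl} gives $N_X(k)\leq(1-\theta/2)\sN(k)$ for $k$ above a dimensional threshold. We may therefore assume \eqref{eq:near}.

For a smooth function $f$ that decays exponentially, define
\[
S_f(\alpha):=-\frac1{\sN(\alpha)}\sum_{l\geq1}\sm(\alpha+l)f(\alpha+l),\qquad\alpha\geq-\tfrac12.
\]
Then $\cD S_f=f$ on $[1,\infty)$, while $\cD S_f(0)=-\sum_{l\geq1}\sm(l)f(l)$. Consequently,
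\begin{equation}\label{eq:inv}
\tr\cD S_f=\sum_jf(\alpha_j)-\sum_{l\geq0}\sm(l)f(l).
\end{equation}

\step{i}{A gain in the Poisson trace} Let $r\leq1/4$ and $f(\alpha)=\zeta(\alpha)r^\alpha$, where $\zeta$ is a fixed smooth function equal to $0$ for $\alpha\leq5/4$ and to $1$ for $\alpha\geq3/2$. The first three derivatives of $f$, and $f$ itself, are bounded by $Cr^{9/8}2^{-\alpha}$. Hence $cr^{-9/8}S_f$ is $2$-admissible. Proposition~\ref{prop:trace}, \eqref{eq:near} and \eqref{eq:inv} give
\[
\sum_jr^{\alpha_j}-Z(r)\leq\sum_{j=2}^{n+2}(r^{\alpha_j}-r)+C\eps r^{9/8}\leq-c\eps r+C\eps r^{9/8}.
\]
Here we used $\alpha_j\geq1$ for $j\geq2$, and $\alpha_{n+2}\geq1+c\eps$. Fix $r=r_0(n)\leq1/4$ so small that the first term dominates. By Lemma~\ref{lem:mono}, there is $c_1=c_1(n)>0$, independent of $\eps_0$, such that
\begin{equation}\label{eq:gain}
\Theta_X(r)\leq1-c_1\eps\qquad\text{for all }r\in[r_0,1).
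\end{equation}

\step{ii}{A majorant of the counting function} Let $k\geq2$ be real. Fix a smooth function $\chi:\R\to[0,1]$ equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$. Set
\[
S_1(\alpha):=\chi(\alpha-k+1)\Bigl(1-\frac{\sN(k)}{\sN(\alpha)}\Bigr).
\]
For $\alpha\geq1$,
\[
\sm(\alpha)\cD S_1(\alpha)=\chi(\alpha-k)\bigl(\sN(k)-\sN(\alpha-1)\bigr)-\chi(\alpha-k+1)\bigl(\sN(k)-\sN(\alpha)\bigr).
\]
This is at least $\sm(\alpha)$ when $\alpha\leq k$, and it is nonnegative when $\alpha>k$. Since $\cD S_1(0)=1-\sN(k)$, we obtain
\begin{equation}\label{eq:maj}
N_X(k)-\sN(k)\leq\tr\cD S_1.
\end{equation}
Now take $r=e^{-1/k}$, and let $S_2:=S_f$ for $f(\alpha)=\sN(k)r^\alpha/Z(r)$. By \eqref{eq:inv} and \eqref{eq:gain},
\begin{equation}\label{eq:S2}
\tr\cD S_2=\sN(k)\bigl(\Theta_X(r)-1\bigr)\leq-c_1\eps\,\sN(k).
\end{equation}

\step{iii}{Comparison of the two traces} We show that $c(S_1-S_2)$ is $k$-admissible. Write $Z=Z(r)$ and note that $\sN(k)/Z\leq C$. We have $S_2=-\sN(k)q/(Z\sN)$, where $q(\alpha):=\sum_{l\geq1}\sm(\alpha+l)r^{\alpha+l}$. As $\sm$ is a polynomial of degree $n-1$,
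\begin{equation}\label{eq:q}
|q^{(i)}(\alpha)|\leq Ck^{n-i}e^{-\alpha/2k},\qquad\alpha\geq-\tfrac12,\quad0\leq i\leq n+3.
\end{equation}
For $\alpha\geq k-1$, this gives $|S_2^{(i)}|\leq Ck^{-i}e^{-\alpha/2k}$ for $i\leq3$. The function $S_1$ vanishes for $\alpha\geq k$, and on $[k-1,k]$ it is $O(1/k)$ together with its first three derivatives. So the required bounds hold for $\alpha\geq k-1$.

For $\alpha\leq k-1$ we have
\[
S_1-S_2=1-\frac{\sN(k)}Z\cdot\frac{Z-q(\alpha)}{\sN(\alpha)}.
\]
At the integers $l=0,\ldots,n-1$, the values $Z-q(l)=\sum_{i\leq l}\sm(i)r^i$ are bounded by $C$. Moreover $|q^{(n)}|\leq C$ by \eqref{eq:q}. Polynomial interpolation at these $n$ points gives
\[
|(Z-q)^{(i)}(\alpha)|\leq C(\alpha+2)^{n-i}
\]
for $i\leq n$. For $n<i\leq3$ and $\alpha\leq k$, the same bound follows from \eqref{eq:q}. Hence $|(S_1-S_2)^{(i)}|\leq C(\alpha+2)^{-i}$ in this range, as required.

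Combining Proposition~\ref{prop:trace} with \eqref{eq:maj} and \eqref{eq:S2}, we arrive at
\[
N_X(k)-\sN(k)\leq\bigl(-c_1+C\eps_0^\gamma+C\eta(k)\bigr)\eps\,\sN(k).
\]
Fix $\eps_0$ with $C\eps_0^\gamma\leq c_1/4$. Then choose $k_n$ above the threshold from the first paragraph of the proof, and so large that $C\eta(k)\leq c_1/4$ for $k\geq k_n$. This proves \eqref{eq:main} with $c_n=\min\{c_1,\theta\}/2$. If $N_X(k)=\sN(k)$ for some $k\geq k_n$, then $\eps(X)=0$, and $X=\bS^n$ by (F1).

\step{iv}{Small degrees} For each of the finitely many integers $0\leq k<k_n$, the degree $\alpha_{\sN(k)+1}(X)$ tends to $k+1$ as $v(X)\to1$. Thus $N_X(k)\leq\sN(k)$ for all of them when $v(X)\geq1-\theta_n$ and $\theta_n$ is small enough.
\end{proof}

\begin{cor}\label{cor:CM}
Let $X\in\mathcal X_n$, and let $k\geq k_n$ be an integer.
\begin{enumerate}
\item If $\alpha_j(\bS^n)=k+1$, then $\alpha_j(X)>k$.
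\item If $j=\sN(k)$, then $\lambda_j(X)\geq\lambda_j(\bS^n)$, with equality only for $X=\bS^n$.
\end{enumerate}
\end{cor}
\begin{proof}
In the first case $j>\sN(k)\geq N_X(k)$. In the second case, if $X\neq\bS^n$, then $j>N_X(k)$, so $\alpha_j(X)>k=\alpha_j(\bS^n)$.
\end{proof}

\section{Proof of Theorem~\ref{thm:yau}}
We use the following result of Huang \cite{XH}.

\begin{thm}\label{thm:huang}
Let $M^{n+1}$ be complete with $\Ric\geq0$ and $\AVR(M)>0$. If $M$ has a unique tangent cone at infinity, with cross-section $X$, then $h_k(M)\leq N_X(k)$ for every $k>0$.
\end{thm}

\begin{proof}[Proof of Theorem~\ref{thm:yau}]
We may assume that $M$ is noncompact.

\step{i}{Euclidean volume growth} Suppose that $\AVR(M)>0$. The tangent cone at infinity is a metric cone \cite{CC}. Its cross-section $X$ belongs to $\mathcal X_n$ and satisfies $v(X)=\AVR(M)$ \cite{Ket1,DPG}. Both inequalities now follow from Theorems~\ref{thm:spec} and~\ref{thm:huang}. If $h_k(M)=\sN(k)$ for some $k\geq k_n$, then $X=\bS^n$. Hence $\AVR(M)=1$, and $M=\R^{n+1}$ by Bishop--Gromov.

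\step{ii}{Smaller volume growth} Suppose that $\AVR(M)=0$ and $k\geq n+1$. Fix $\eta>0$, and let $\theta$ be given by Lemma~\ref{lem:collapse} with $N=n+1$. Put $D=h_k(M)$. On the space of harmonic functions of growth at most $k$, consider the quadratic forms $A_R(u):=\int_{B(p,R)}u^2\,\ud\vol$. They are positive definite by unique continuation, and $\det A_R=O(R^{D(2k+n+1)})$ in any fixed basis. Hence there are arbitrarily large $R$ with
\[
\det A_{2R}\leq2^{D(2k+n+2)}\det A_R.
\]
Choose such an $R$ and rescale so that $R=1$. Since $\AVR(M)=0$, we can arrange that $\vol B(p,4)\leq\theta$ after rescaling.

Let $L=\lceil k\rceil$ and $R_l=1+l/L$. Applying the arithmetic-geometric mean inequality to all the eigenvalues of the matrices $A_{R_{l+1}}^{-1}A_{R_l}$, we find
\[
\frac1L\sum_{l=0}^{L-1}\tr\bigl(A_{R_{l+1}}^{-1}A_{R_l}\bigr)\geq2^{-(2k+n+2)/L}D\geq\frac D{16}.
\]
Let $f_1,\ldots,f_D$ be an orthonormal basis for $A_{R_{l+1}}$, and let $y\in B(p,R_l)$. After an orthogonal change of basis, only $f_1$ can be nonzero at $y$. The mean value inequality of Li and Schoen \cite{LS} therefore gives
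\[
\sum_if_i(y)^2\leq\frac C{\vol B\bigl(y,R_{l+1}-d(p,y)\bigr)}.
\]
The integral of the left side over $B(p,R_l)$ is the trace above. For fixed $y$, the successive radii $R_{l+1}-d(p,y)$ that occur are at least $1/L,2/L,\ldots$. By Lemma~\ref{lem:collapse},
\[
D\leq\frac CL\sum_{i=1}^LI(i/L)\leq\frac CL\sum_{i=1}^L\Bigl(\eta\,(L/i)^{n+1}+C\theta^{-n-1}\Bigr)\leq C\eta k^n+C\theta^{-n-1}.
\]
Recall that $\sN(k)\geq2k^n/n!$. Choosing first $\eta$ and then $k_n'\geq k_n$ in terms of $n$, we obtain $h_k(M)<\sN(k)$ for all $k\geq k_n'$. This completes the proof.
\end{proof}

\end{document}
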